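# Lift-and-project does not reduce the integrality gap of the TSP subtour relaxation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For both the asymmetric and the symmetric metric TSP on $n$ cities, we prove that $o(n)$ rounds of the Sherali–Adams or Lovász–Schrijver $\mathrm{LS}_+$ hierarchy leave the worst-case integrality gap of the subtour relaxation asymptotically unchanged. The same holds for $o(\sqrt n)$ levels of the Lasserre hierarchy. In particular, the gap for the asymmetric TSP stays at least $2-o(1)$. The previous bounds were $3/2-o(1)$ after one round on a weaker relaxation, and about $1+1/(2r+3)$ after $r$ Sherali–Adams rounds on the standard one. We also treat the path variants, and show that the gaps survive polynomially many rounds even when a bound on the tour length is lifted with the other constraints.

## 1. Introduction

An instance $I=(V,d)$ of the asymmetric TSP (ATSP) consists of at least three cities and nonnegative distances that satisfy the triangle inequality and are not all zero. We put $d(v,v)=0$. The *subtour polytope*, or standard relaxation, has a variable $x_e\in[0,1]$ for each arc, with constraints
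$$x(\delta^+(v))=x(\delta^-(v))=1\quad(v\in V),\qquad x(\delta^+(S))\ge 1\quad(\emptyset\ne S\subsetneq V).$$
The weaker *balanced* relaxation replaces the degree equations by $x(\delta^+(v))=x(\delta^-(v))$. In the symmetric TSP the variables are indexed by undirected edges, and the constraints are $x(\delta(v))=2$ and $x(\delta(S))\ge2$.

Write $\mathrm{OPT}(I)$ for the length of a shortest tour and $\mathrm{LP}(I)$ for the minimum of $d\cdot x$ over the subtour polytope. Both are positive. Let $\alpha_{\rm A}$ and $\alpha_{\rm S}$ be the suprema of $\mathrm{OPT}/\mathrm{LP}$ for the asymmetric and symmetric problems. Their values are unknown. Charikar, Goemans and Karloff [CGK] proved $\alpha_{\rm A}\ge2$, and a recent preprint [HY] gives $\alpha_{\rm A}<12.27$. The classical bound $\alpha_{\rm S}\ge4/3$ is conjectured to be tight.

We ask how much these gaps shrink under the hierarchies of Sherali–Adams (SA) [SA], Lovász–Schrijver (LS and $\mathrm{LS}_+$) [LS], and Lasserre (Las) [Las].

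### Previous results

Watson [W] proved that the ATSP gap is at least $3/2-o(1)$ after one round of LS, equivalently SA, on the balanced relaxation. He asked for four improvements: superconstantly many rounds, the standard relaxation, the ratio $2$, and $\mathrm{LS}_+$.

The strongest later results I know are due to Cheriyan, Gao, Georgiou and Singla [CGGS]. After $r$ rounds of SA they obtain the gaps
$$1+\frac{1-\varepsilon}{2r+3}\ \ \text{(standard)},\qquad 1+\frac{1-\varepsilon}{r+1}\ \ \text{(balanced)},\qquad 1+\frac{2-\varepsilon}{3r+4}\ \ \text{(asymmetric path)}.$$
These bounds tend to $1$ as $r$ grows, and they do not apply to $\mathrm{LS}_+$ or Lasserre. The authors raise the possibility of ratio $2$ for constantly many SA rounds.

For the symmetric problem, Cheung [C] proved a gap of $4/3-o(1)$ after $o(n)$ rounds of $\mathrm{LS}_+$. Watson deduced $3/2-o(1)$ for the symmetric path problem. He also asked for any nontrivial bound for the symmetric TSP after two rounds of SA. I know of no comparable earlier bound for the Lasserre hierarchy in any of these variants.

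### New results

For a hierarchy $H$, let $\mathrm{gap}_H(n,r)$ be the supremum, over $n$-city instances, of $\mathrm{OPT}/\min\{d\cdot x:x\in H^r(P)\}$, where $P$ is the subtour polytope.

**Theorem 1.** *Let $\alpha=\alpha_{\rm A}$ for the ATSP and $\alpha=\alpha_{\rm S}$ for the symmetric TSP. Then*
$$\lim_{n\to\infty}\mathrm{gap}_H(n,r(n))=\alpha$$
*in each of the following cases:*

*(a) $H\in\{\mathrm{SA},\mathrm{LS},\mathrm{LS}_+\}$ and $r(n)=o(n)$;*

*(b) $H=\mathrm{Las}$ and $r(n)=o(\sqrt n)$.*

*In particular, these gaps are at least $2-o(1)$ for the ATSP and at least $4/3-o(1)$ for the symmetric TSP.*

This achieves Watson's four improvements simultaneously and answers the two SA questions above. The ratio is best possible, whatever $\alpha$ turns out to be. The range in (a) is essentially best possible too, because $n$ rounds are exact (Section 7).

Theorem 1 follows from a statement about individual instances. A *blow-up* of $I$ replaces each city by one or more copies, where a copy of $u$ is at distance $d(u,v)$ from a copy of $v$. Blowing up preserves $\mathrm{OPT}$: one can visit the copies of a city consecutively, and conversely one can shortcut repeated visits.

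**Theorem 2.** *Let $I$ be an asymmetric or symmetric instance and let $0<\varepsilon\le1$. There is $c>0$ such that, for every sufficiently large $n$, some $n$-city blow-up of $I$ has the following property. If $P$ is its subtour polytope, then each of the sets*
$$\mathrm{SA}^{\lfloor cn\rfloor}(P)\cap \mathrm{LS}_+^{\lfloor cn\rfloor}(P)\qquad\text{and}\qquad \mathrm{Las}^{\lfloor c\sqrt n\rfloor}(P)$$
*contains a point of cost at most $(1+\varepsilon)\mathrm{LP}(I)$. For the ATSP, the same holds with the balanced relaxation in place of $P$.*

Zero distances are not essential. Adding $\eta/n$ to every distance between distinct cities preserves the triangle inequality and adds exactly $\eta$ to the cost of every point of the subtour polytope.

**Theorem 3.** *For the hierarchies and ranges of Theorem 1, the limit inferior of the integrality gap is at least $\alpha_{\rm A}\ge 2$ for the standard relaxation of the asymmetric $s$–$t$ path TSP, and at least $3/2$ for that of the symmetric $s$–$t$ path TSP.*

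A hierarchy can become stronger if the objective is turned into a constraint before lifting (see [KMN]). Let $P_U$ be $P$ with the additional constraint $d\cdot x\le U$. The full gap survives this as well, for fewer rounds.

**Theorem 4.** *For either tour problem, let $1<\gamma<\alpha$. There is $c>0$ such that the following hold for every sufficiently large $n$.*

*(a) For some $n$-city instance and some $U>0$, we have $\mathrm{OPT}\ge\gamma U$ and $\mathrm{SA}^r(P_U)\cap\mathrm{LS}_+^r(P_U)\neq\emptyset$ for $r=\lfloor c\sqrt n\rfloor$.*

*(b) For some $n$-city instance and some $U>0$, we have $\mathrm{OPT}\ge\gamma U$ and $\mathrm{Las}^r(P_U)\ne\emptyset$ for $r=\lfloor cn^{1/5}\rfloor$.*

### The idea and its sources

Start with the zero-cost cycle cover of a blow-up that has one cycle through the copies of each city. We build $N=\Theta(n)$ disjoint *switches* into it. Turning on any one switch produces a Hamiltonian cycle that contains, at the level of the original cities, $K$ times an optimal LP solution. Here $K$ is a large constant.

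If $y\in\{0,1\}^N$ records the switches, the cut constraints that matter all follow from the single inequality $K\sum_i y_i\ge1$. The hierarchies cannot substantially improve this inequality. They therefore accept a solution that turns on about $1/K$ switches on average, and its cost is about $\mathrm{LP}(I)$.

Several ingredients have precedents:

- Cheung [C] used large cliques in his TSP instances.
- Georgiou et al. [G+] certified SA and $\mathrm{LS}_+$ solutions by a single distribution on possibly infeasible 0/1 points.
- The inequality $K\sum_i y_i\ge1$ is a standard hard example. See [CD] for $\mathrm{LS}_+$, [Lau] for SA, and [K, KPW] for its Lasserre rank.
- Lemmas 6 and 7 use Minsky–Papert symmetrization [MP] and the square interpolation nodes of Špalek's dual polynomial for OR [Š], rescaled as in [BT].
- Ghosh and Tulsiani [GT] proved an analogous transfer from basic LP gaps to SA gaps for constraint satisfaction problems, by different methods.

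The main new step is to embed this one inequality into a blow-up of an arbitrary TSP instance with almost no loss in the gap.

## 2. Hierarchies and distributions

Let $P=\{x\in\mathbb R^E:g(x)\ge0\text{ for all }g\in\mathcal G\}$. Here $\mathcal G$ is a finite set of affine functions, called *constraints*, that includes $x_e$ and $1-x_e$ for all $e$. An equation counts as two constraints. Polynomials are reduced modulo $x_e^2=x_e$.

A *product test of order $r$* is a product of at most $r$ factors of the form $x_e$ or $1-x_e$. A *square test of order $r$* is the square of a polynomial of degree at most $r$. The hierarchies are defined as follows.

- $\mathrm{SA}^r(P)$ consists of the points $(\tilde{\mathbb E}x_e)_{e\in E}$, where $\tilde{\mathbb E}$ is a linear functional on polynomials of degree at most $r+1$ such that $\tilde{\mathbb E}1=1$ and $\tilde{\mathbb E}[\tau g]\ge0$ for all $g\in\mathcal G$ and all product tests $\tau$ of order $r$.
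- $\mathrm{Las}^r(P)$ is defined in the same way, with square tests and polynomials of degree at most $2r+2$. It also requires $\tilde{\mathbb E}[f^2]\ge0$ whenever $\deg f\le r+1$.
- A point $x$ lies in $\mathrm{LS}(Q)$ if some symmetric matrix $Y$, with rows $Y_0$ and $Y_e$ $(e\in E)$, satisfies $Y_0=\operatorname{diag}Y=(1,x)$ and $Y_e,\,Y_0-Y_e\in\{\lambda(1,z):\lambda\ge0,\ z\in Q\}$ for all $e$. For $\mathrm{LS}_+(Q)$, the matrix must also be positive semidefinite. The $r$-th round is the $r$-th iterate of the operator.

A random vector $x\in\{0,1\}^E$ *passes* a test $\tau$ if $\mathbb E[\tau(x)g(x)]\ge0$ for all $g\in\mathcal G$. It need not take its values in $P$.

**Lemma 5.** *If $x$ passes all product tests of order $r$, then $\mathbb Ex\in\mathrm{SA}^r(P)\cap\mathrm{LS}_+^r(P)$. If it passes all square tests of order $r$, then $\mathbb Ex\in\mathrm{Las}^r(P)$.*

*Proof.* For SA and Las, take $\tilde{\mathbb E}=\mathbb E$.

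For $\mathrm{LS}_+$ we use induction on $r$. The test $1$ gives the case $r=0$. For $r\ge1$, let $Y=\mathbb E[(1,x)(1,x)^{\mathsf T}]$. This matrix is positive semidefinite, and $Y_0=\operatorname{diag}Y=(1,\mathbb Ex)$. Moreover,
$$Y_e=\Pr[x_e=1]\,\bigl(1,\mathbb E[x\mid x_e=1]\bigr),\qquad Y_0-Y_e=\Pr[x_e=0]\,\bigl(1,\mathbb E[x\mid x_e=0]\bigr),$$
where an event of probability zero gives the zero vector. Each conditional distribution passes all product tests of order $r-1$. By induction, its mean lies in $\mathrm{LS}_+^{r-1}(P)$. ∎

## 3. Switching families

This section does not involve the TSP. Write $|y|=\sum_i y_i$, and let $\mathbf 1_i$ be the $i$-th unit vector.

**Lemma 6.** *Let $B,r\ge1$ be integers, and put $m_j=1+Bj^2$ for $0\le j\le r$. There are real numbers $\lambda_0,\dots,\lambda_r$ with $\sum_j|\lambda_j|\le e^{6/B}$ such that $q(0)=\sum_j\lambda_jq(m_j)$ for every univariate polynomial $q$ of degree at most $r$.*

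*Proof.* Take the Lagrange coefficients $\lambda_j=\prod_{i\ne j}m_i/(m_i-m_j)$. Then
$$\lambda_0=\prod_{i=1}^r\Bigl(1+\frac1{Bi^2}\Bigr)\le e^{2/B}.$$
For $j\ge1$, the factor with $i=0$ has absolute value $1/(Bj^2)$. Hence
$$|\lambda_j|\le\frac{\lambda_0}{Bj^2}\prod_{\substack{1\le i\le r\\ i\ne j}}\frac{i^2}{|i^2-j^2|}=\frac{\lambda_0}{Bj^2}\cdot\frac{2\,(r!)^2}{(r-j)!\,(r+j)!}\le\frac{2\lambda_0}{Bj^2}.$$
The equality uses $\prod|i-j|=(j-1)!\,(r-j)!$ and $\prod(i+j)=(r+j)!/(2j\cdot j!)$, with both products over the displayed range. Since $\sum_{j\ge1} j^{-2}\le2$, we get $\sum_j|\lambda_j|\le\lambda_0(1+4/B)\le e^{6/B}$. ∎

For the rest of this section, fix $0<\delta\le1$ and positive integers $h,K,B,r$ with
$$K\ge1+4/\delta,\qquad B\ge48/\delta,\qquad h\mid B.$$
Let $\Omega=\{0\}\cup\{y\in\{0,1\}^N:|y|\equiv1\pmod h\}$.

**Lemma 7.** *(a) If $N\ge2r/\delta$, there is a distribution on $\{0,\mathbf 1_1,\dots,\mathbf 1_N\}\subseteq\Omega$ such that*
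$$K\,\mathbb E|y|\le1+\delta\qquad\text{and}\qquad\mathbb E\bigl[\tau(y)\,(K|y|-1)\bigr]\ge0\tag{1}$$
*for every product test $\tau$ of order $r$.*

*(b) If $N\ge1+Br^2$, there is a distribution on $\Omega$ that satisfies (1) for every square test $\tau$ of order $r$.*

*Proof.* (a) Give each $\mathbf 1_i$ probability $(1+\delta)/(KN)$, and give the remaining probability to $0$. Then $K\,\mathbb E|y|=1+\delta$.

If $\tau(0)=0$, then $\tau(y)(K|y|-1)\ge0$ pointwise. If $\tau(0)=1$, then $\tau(\mathbf 1_i)=1$ for at least $N-r$ indices $i$. In that case
$$\mathbb E[\tau(y)\,K|y|]\ge(1+\delta)(1-r/N)\ge(1+\delta)(1-\delta/2)\ge1\ge\mathbb E\tau.$$

(b) Take $m_j$ and $\lambda_j$ from Lemma 6, and let $\Lambda=\sum_j|\lambda_j|$. Then $\Lambda^2\le e^{\delta/4}$. For each $j$, with probability
$$p_j=\frac{\Lambda|\lambda_j|}{Km_j-1},$$
choose $y$ uniformly among the vectors of weight $m_j$. With the remaining probability, put $y=0$. This is well defined, because $m_j\le N$ and $\sum_jp_j\le\Lambda^2/(K-1)<1$. The support lies in $\Omega$ because $h\mid B$. Also,
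$$K\,\mathbb E|y|=\sum_jp_jKm_j\le\Lambda^2\frac K{K-1}\le e^{\delta/2}\le1+\delta.$$

Now let $f$ be multilinear of degree at most $r$. The average of a degree-$a$ monomial over the vectors of weight $m$ is $\binom ma/\binom Na$. So the average of $f$ over those vectors is $q(m)$ for a polynomial $q$ of degree at most $r$, and $q(0)=f(0)$. By Cauchy–Schwarz and Jensen's inequality,
$$f(0)^2=\Bigl(\sum_j\lambda_jq(m_j)\Bigr)^2\le\Lambda\sum_j|\lambda_j|\,q(m_j)^2\le\sum_jp_j(Km_j-1)\,\mathbb E\bigl[f^2\bigm| |y|=m_j\bigr].$$
The right side is the contribution of the nonzero vectors to $\mathbb E[f^2\,(K|y|-1)]$. The zero vector contributes at least $-f(0)^2$, so the total is nonnegative. ∎

**Definition.** A *$(K,h)$-switching family with $N$ switches* in $P$ is an affine map $X:\mathbb R^N\to\mathbb R^E$ with these properties:

- **(S1)** Every coordinate of $X(y)$ is one of the functions $0$, $1$, $y_i$, $1-y_i$.
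- **(S2)** $X(y)\in P$ for every $y\in\{0,1\}^N$ with $|y|\equiv1\pmod h$.
- **(S3)** $X(\mathbf 1_i/K)\in P$ for every $i$.

**Proposition 8.** *Let $X$ be such a family. Draw $y$ from the distribution of Lemma 7(a), respectively 7(b). Then*
$$\mathbb E[\tau(y)\,g(X(y))]\ge0\tag{2}$$
*for every constraint $g$ of $P$ and every product test, respectively square test, $\tau$ of order $r$ in the variables $y$. Consequently, $\mathbb EX(y)$ lies in $\mathrm{SA}^r(P)\cap\mathrm{LS}_+^r(P)$, respectively in $\mathrm{Las}^r(P)$.*

*Proof.* Write $g(X(y))=g_0+\sum_ig_iy_i$. If $g_0\ge0$, then $g(X(y))\ge0$ on all of $\Omega$ by (S2). Since tests are nonnegative, (2) follows.

If $g_0<0$, then (S3) gives $g_i\ge K|g_0|$ for every $i$. Therefore
$$g(X(y))\ge|g_0|\,(K|y|-1)\qquad\text{for all }y\in\{0,1\}^N,$$
and (2) follows from (1).

By (S1), substituting $x=X(y)$ into a test of order $r$ gives either zero or a test of the same type and order in $y$. So Lemma 5 applies. ∎

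## 4. Switching families for the TSP

Fix an instance $(V,d)$ with $k=|V|$. We work with arcs even when $d$ is symmetric. For a permutation $\rho$ of $V$, put $d(\rho)=\sum_vd(v,\rho(v))$.

A *template* is a pair $(\pi,w)$, where $\pi$ is a permutation of $V$ and $w$ is a rational doubly stochastic $V\times V$ matrix such that
$$\sum_{u\in A,\ v\notin A}w_{uv}\ge1\qquad\text{whenever }\emptyset\ne A\subsetneq V\text{ and }\pi(A)=A.\tag{3}$$
For tours, $\pi$ will be the identity and $w$ will come from an optimal LP solution. A different $\pi$ is needed only for symmetric paths.

**Lemma 9.** *Let $(\pi,w)$ be a template with $d\cdot w>0$, let $v_0\in V$, and let $0<\delta\le1$. There are an integer $K\ge1+4/\delta$ and a number $C$ with $0<C\le(1+\delta)K\,d\cdot w$ for which the following holds.*

*For all $N\ge1$ and $n\ge k(N(K+1)+1)$, some $n$-city blow-up has a $(K,k!)$-switching family $X$ with $N$ switches in its directed subtour polytope, such that:*

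*(i) for every $y\in\{0,1\}^N$, the vector $X(y)$ is a cycle cover of cost $d(\pi)+C|y|$;*

*(ii) of any two opposite arcs, at least one has identically zero coordinate in $X$;*

*(iii) for each $v\ne v_0$, some arc from a copy of $v$ to a copy of $\pi(v)$ has coordinate identically $1$.*

*Proof.* Choose $K\ge1+4/\delta$ such that $Kw$ is integral and $k\max_{u,v}d(u,v)\le\delta K\,d\cdot w$. All row and column sums of $Kw$ equal $K$. By König's theorem on regular bipartite multigraphs, $Kw$ is a sum of $K$ permutation matrices. Call the corresponding permutations $\rho_1,\dots,\rho_K$.

Choose one more permutation $\rho_{K+1}$ so that, with $\sigma=\rho_{K+1}\circ\cdots\circ\rho_1$, the permutation $\pi\circ\sigma$ is a single $k$-cycle. This is possible because a suitable $\rho_{K+1}$ makes $\sigma$ any prescribed permutation. Put
$$C=\sum_{j=1}^{K+1}d(\rho_j)=K\,d\cdot w+d(\rho_{K+1})\le(1+\delta)K\,d\cdot w.$$

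*Construction.* Let $L=N(K+1)$. The cities are the pairs $(v,l)$ with $v\in V$ and $0\le l\le L$, together with $n-k(L+1)$ extra copies of $v_0$. The city $(v,l)$ is a copy of $v$ and lies in *layer* $l$. For $y\in\{0,1\}^N$, let $X(y)$ consist of the following arcs.

- *Switch arcs.* For $1\le i\le N$ and $1\le j\le K+1$, put $l=(i-1)(K+1)+j$. For each $v$, use the arc $(v,l-1)\to(v,l)$ if $y_i=0$, and the arc $(v,l-1)\to(\rho_j(v),l)$ if $y_i=1$.
- *Closing arcs.* For each $v$, use the arc $(v,L)\to(\pi(v),0)$. For $v=v_0$, subdivide this arc by the extra copies of $v_0$, in a fixed order.

Every city has one entering and one leaving arc. The closing arcs cost $d(\pi)$ in total. A switch costs $0$ when off and $C$ when on. This proves (i).

Property (ii) holds because there are at least three layers and the arcs follow their cyclic order. The closing arcs give (iii). Each arc indicator is $0$, $1$, $y_i$ or $1-y_i$, so $X$ extends to an affine map satisfying (S1).

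*Proof of (S2).* Every cycle of $X(y)$ meets layer $0$. Starting at $(v,0)$, it next returns to that layer at $(\pi(\sigma^{|y|}(v)),0)$. If $|y|\equiv1\pmod{k!}$, then $\sigma^{|y|}=\sigma$. The return map is then the $k$-cycle $\pi\circ\sigma$, so $X(y)$ is a Hamiltonian cycle.

*Proof of (S3).* The point
$$x=X(\mathbf 1_i/K)=\Bigl(1-\frac1K\Bigr)X(0)+\frac1K\,X(\mathbf 1_i)$$
is a convex combination of cycle covers. It therefore satisfies the degree equations and the bounds $0\le x_e\le 1$. Let $S$ be a nonempty proper set of cities of the blow-up.

Suppose an arc of $X(0)$ leaves $S$. An arc of the Hamiltonian cycle $X(\mathbf 1_i)$ also leaves $S$, so $x(\delta^+(S))\ge1$.

Otherwise $S$ is a union of cycles of $X(0)$. It then consists of all copies of the cities in some set $A$ with $\emptyset\ne A\subsetneq V$ and $\pi(A)=A$. By (3), the number of arcs of $X(\mathbf 1_i)$ leaving $S$ is at least
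$$\sum_{j=1}^K\bigl|\{u\in A:\rho_j(u)\notin A\}\bigr|=K\sum_{u\in A,\ v\notin A}w_{uv}\ge K.$$
Again $x(\delta^+(S))\ge1$. ∎

**Forgetting orientations.** Suppose $d$ is symmetric, and put $\bar X_{\{u,v\}}=X_{(u,v)}+X_{(v,u)}$. By (ii), every coordinate of $\bar X$ is a coordinate of $X$, so (S1) and the variable bounds are preserved. The directed degree and cut constraints imply the undirected ones. Hence $\bar X$ is a switching family in the undirected subtour polytope, with the same costs.

**Proof of Theorem 2.** Let $x^*$ be a rational optimal LP solution for $I$. For $u\neq v$, put $w_{uv}=x^*_{(u,v)}$ in the asymmetric case and $w_{uv}=x^*_{\{u,v\}}/2$ in the symmetric case. Put $w_{vv}=0$. Then $(\mathrm{id},w)$ is a template, $d(\mathrm{id})=0$, and $d\cdot w=\mathrm{LP}(I)$.

Apply Lemma 9 with $\delta=\varepsilon/3$ and
$$N=\Bigl\lfloor\frac{n-k}{k(K+1)}\Bigr\rfloor,$$
and forget orientations in the symmetric case. Let $h=k!$ and $B=h\lceil48/\delta\rceil$. The numbers $k,K,B$ do not depend on $n$. So for a small enough $c>0$ and all large $n$,
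$$N\ge2\lfloor cn\rfloor/\delta\qquad\text{and}\qquad N\ge1+B\lfloor c\sqrt n\rfloor^2.$$
Proposition 8 now gives a point in each of the two required sets. By (1) and Lemma 9(i), its cost is
$$C\,\mathbb E|y|\le(1+\delta)^2\,d\cdot w\le(1+\varepsilon)\mathrm{LP}(I).\tag{4}$$
The balanced polytope contains the directed subtour polytope. So $X$ is also a switching family in the balanced polytope, and the same argument applies there. ∎

**Proof of Theorem 1.** Since $H^r(P)\subseteq P$, we always have $\mathrm{gap}_H(n,r)\le\alpha$.

For the lower bound, fix $I$ and $\varepsilon$. For large $n$, the number $r(n)$ is at most the number of rounds supplied by Theorem 2. The relaxations shrink as $r$ grows, $\mathrm{LS}_+^r(P)\subseteq\mathrm{LS}^r(P)$, and blow-ups preserve $\mathrm{OPT}$. Therefore
$$\liminf_{n\to\infty}\mathrm{gap}_H(n,r(n))\ge\frac{\mathrm{OPT}(I)}{(1+\varepsilon)\mathrm{LP}(I)}.$$
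Let $\varepsilon\to0$ and take the supremum over $I$. ∎

## 5. Paths: proof of Theorem 3

We use the standard path relaxations, as in [W]. They impose $0\le x_e\le1$, the degrees of a Hamiltonian $s$–$t$ path, and the following constraints for nonempty proper sets $S$.

- In the asymmetric case, $x(\delta^+(S))\ge1$ if $t\notin S$, and $x(\delta^-(S))\ge1$ if $s\notin S$.
- In the symmetric case, $x(\delta(S))\ge1$ if $S$ separates $s$ from $t$, and $x(\delta(S))\ge2$ otherwise.

Suppose a point of the subtour polytope has value $1$ on the arc $(t,s)$, respectively on the edge $\{s,t\}$. Setting that coordinate to zero gives a point of the path polytope. Thus deleting an arc supplied by Lemma 9(iii) turns our switching family into one in a path polytope.

Let the deleted arc run from a copy $t$ of $v$ to a copy $s$ of $\pi(v)$. As in the proof of Theorem 2, we obtain points that survive $\Omega(n)$ rounds of SA and $\mathrm{LS}_+$, or $\Omega(\sqrt n)$ Lasserre levels. Their cost is at most
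$$d(\pi)-d(v,\pi(v))+(1+\varepsilon)\,d\cdot w.\tag{5}$$

*Asymmetric paths.* Take any ATSP instance $I$, the template used for Theorem 2, and any $v\ne v_0$. Then (5) equals $(1+\varepsilon)\mathrm{LP}(I)$. The endpoints $s$ and $t$ are copies of the same city. So every Hamiltonian $s$–$t$ path closes to a tour at no extra cost, and hence costs at least $\mathrm{OPT}(I)$. This gives the bound $\alpha_{\rm A}$.

*Symmetric paths.* Let $\ell\ge2$, and let $d$ be the shortest-path metric of the cycle $\mathbb Z_{2\ell}$. Let $\pi$ be the cyclic permutation $(0\ 1\ \cdots\ \ell)$, fixing all other cities. Define the nonzero entries of $w$ by
$$w_{i,i+1}=w_{i+1,i}=\tfrac12\quad(\ell\le i<2\ell),\qquad w_{00}=w_{\ell\ell}=\tfrac12,\qquad w_{ii}=1\quad(0<i<\ell).$$
This matrix is symmetric and doubly stochastic, and $d\cdot w=\ell$.

To check (3), we may complement $A$ and assume $A\subseteq\{\ell+1,\dots,2\ell-1\}$. At least two edges of the path $\ell,\ell+1,\dots,2\ell$ then have exactly one end in $A$, and each contributes $1/2$. So $(\pi,w)$ is a template. With $v=\ell$ and $v_0=0$, the bound (5) equals $(2+\varepsilon)\ell$.

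A Hamiltonian $s$–$t$ path in the blow-up yields a walk of the same length in the cycle, from $0$ to $\ell$, that visits every vertex. In this walk only $0$ and $\ell$ have odd degree. The edge multiplicities are therefore all odd on one half of the cycle and all even on the other half. At most one edge is unused. So the length is at least $\ell+2(\ell-1)=3\ell-2$. Letting $\ell\to\infty$ and $\varepsilon\to0$ gives the bound $3/2$. ∎

## 6. Lifting the objective: proof of Theorem 4

The distributions above occasionally produce very expensive tours, which a lifted cost constraint could detect. We prevent this by joining many independent copies.

Choose $I$ and $0<\delta\le1$ with $\mathrm{OPT}(I)\ge\gamma(1+\delta)^3\mathrm{LP}(I)$. Use the template from the proof of Theorem 2, with the constants $K,C,B$ for this $\delta$. Put $b=(1+\delta)^2\mathrm{LP}(I)$, and fix a city $o\ne v_0$. The integers $M$ and $N$ will be chosen below.

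**The instance.** Take $M$ disjoint blow-ups $W_1,\dots,W_M$ from Lemma 9. Let $X^1,\dots,X^M$ be their directed switching families, each with $N$ switches. For a city $z$, let $\phi_a(z)\in V$ be its original city if $z\in W_a$, and let $\phi_a(z)=o$ otherwise. Define
$$d'(z,z')=\sum_{a=1}^Md(\phi_a(z),\phi_a(z')).$$
These distances satisfy the triangle inequality, and they are symmetric if $d$ is. Each $\phi_a$ maps a tour to a closed walk through all of $V$, so the new optimum is at least $M\cdot\mathrm{OPT}(I)$. With $U=(1+\delta)Mb$, this is at least $\gamma U$.

**The distribution.** By Lemma 9(iii), the cover $X^a$ always contains an arc $(t_a,s_a)$ between two copies of $o$. Call the cities $s_a,t_a$ *ports*. Let $Z(y^1,\dots,y^M)$ be the union of the covers $X^a(y^a)$, with each arc $(t_a,s_a)$ replaced by $(t_a,s_{a+1})$, indices modulo $M$.

Then $Z$ is a cycle cover, and all ports lie on one of its cycles. Its cost is $\sum_ac_a$, where $c_a=C|y^a|$. It also satisfies (S1) and property (ii) of Lemma 9. In the symmetric case we forget orientations; each undirected cut constraint then evaluates to $2(Z(\delta^+(S))-1)$, so it suffices to treat directed cuts.

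Draw the vectors $y^a$ independently, using Lemma 7(a) for part (a) and Lemma 7(b) for part (b). As in (4), $\mathbb Ec_a\le b$. By Lemma 5 and (S1), it suffices to check every constraint of $P_U$ against every test $\tau$ of the relevant type and of order $r$ in the variables $y^1,\dots,y^M$. The degree equations and variable bounds hold pointwise.

**Cut constraints.** If $S$ separates two ports, then $Z(\delta^+(S))\ge1$ pointwise. Otherwise, since $Z(\delta^+(S))=Z(\delta^-(S))$, we may complement $S$ and assume that it contains no port.

Choose $a$ with $S_a=S\cap W_a\ne\emptyset$. Then $S_a$ is a proper subset of $W_a$. Every arc of $X^a(y^a)$ that leaves $S_a$ belongs to $Z$ and leaves $S$. Hence
$$Z(\delta^+(S))-1\ \ge\ X^a(y^a)(\delta^+(S_a))-1.$$
Condition on all $y^{a'}$ with $a'\ne a$. Then $\tau$ becomes zero or a test of the same type and order in $y^a$. So (2) gives $\mathbb E[\tau\cdot(Z(\delta^+(S))-1)]\ge0$.

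**The cost constraint in (a).** Take $N=\lceil2r/\delta\rceil$ and $M=\lceil rC/(\delta b)\rceil$. Here $c_a\le C$ always. A product test $\tau$ involves at most $r$ of the vectors $y^a$ and is independent of the others. Therefore
$$\mathbb E\Bigl[\tau\sum_ac_a\Bigr]\le(Mb+rC)\,\mathbb E\tau\le U\,\mathbb E\tau.$$
This construction needs $O(MN)=O(r^2)$ cities.

**The cost constraint in (b).** Take $N=1+Br^2$, and note that $0\le c_a\le CN$. Let $\tau=f^2$ with $\deg f\le r$. Let $\mathbb E_a$ denote averaging over $y^a$, and write $\|f\|^2=\mathbb Ef^2$.

We use the Efron–Stein decomposition. The operators $\mathbb E_a$ are commuting orthogonal projections. So $f$ is an orthogonal sum $\sum_{A\subseteq\{1,\dots,M\}}f_A$, where $\mathbb E_af_A=0$ for $a\in A$ and $\mathbb E_af_A=f_A$ for $a\notin A$. Each monomial of $f$ involves at most $r$ of the vectors $y^a$, so $f_A=0$ whenever $|A|>r$. Consequently,
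$$\sum_a\|f-\mathbb E_af\|^2=\sum_A|A|\,\|f_A\|^2\le r\|f\|^2.\tag{6}$$

Pointwise, we have
$$f^2\le(1+\delta/2)(\mathbb E_af)^2+(1+2/\delta)(f-\mathbb E_af)^2.$$
Multiply by $c_a$, take expectations, and sum over $a$. The function $\mathbb E_af$ is independent of $c_a$ and has norm at most $\|f\|$. Together with (6), this gives
$$\mathbb E\Bigl[f^2\sum_ac_a\Bigr]\le\Bigl((1+\delta/2)Mb+(1+2/\delta)\,CNr\Bigr)\|f\|^2.$$
For $M=\lceil2(1+2/\delta)CNr/(\delta b)\rceil$, the right side is at most $U\|f\|^2$. This construction needs $O(MN)=O(r^5)$ cities.

In both parts, a sufficiently small $c$ makes the required number of cities at most $n$. Lemma 9 lets us enlarge $W_1$ so that the total is exactly $n$. ∎

## 7. Limits of the results

**After $n$ rounds, SA, LS and $\mathrm{LS}_+$ are exact.** This is a standard type of argument (compare [CD]). Let $Q$ be a convex subset of the subtour polytope, and let $x\in\mathrm{LS}(Q)$ have matrix $Y$. Put $F=\{e:x_e=1\}$.

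Since the coordinates of every point of $Q$ sum to $n$, symmetry of $Y$ gives $\sum_eY_e=nY_0$. Also $Y_e=Y_0$ for $e\in F$. If $|F|<n$, it follows that
$$Y_0=\frac1{n-|F|}\sum_{e\notin F}Y_e.$$
So $x$ is a convex combination of points of $Q$ with at least $|F|+1$ coordinates equal to $1$. Iterating shows that $\mathrm{LS}^n(P)$ is the convex hull of the tours. Both SA and $\mathrm{LS}_+$ are at least as strong as LS [Lau].

**Our Lasserre method stops near $\sqrt n$.** Suppose a random directed cycle cover $x$ passes all square tests of order $r\le n$, and let $z=x(\delta^+(S))\in\{0,\dots,n\}$ for a fixed cut $S$. Apply the test $T_r\bigl(\frac{n+1-2z}{n-1}\bigr)^2$ to the constraint $z-1\ge0$, where $T_r$ is the Chebyshev polynomial. Since $|T_r|\le1$ on $[-1,1]$, we get
$$\Pr[z=0]\le n\,T_r\Bigl(1+\frac2{n-1}\Bigr)^{-2}\le 4n\,e^{-\Omega(r/\sqrt n)}.$$
Our distributions violate some fixed cuts with constant probability, so they cannot work for $r\gg\sqrt n\log n$.

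Whether the full gap survives $o(n)$ Lasserre levels remains open. Our instances are also weighted, so the results do not settle the corresponding questions for shortest-path metrics of unweighted graphs.
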